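# The Beilinson regulator on $K_2$ of a curve over a number field is surjective

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $C$ be a smooth projective curve of genus $\gamma$ over a number field $K$. We prove that the regulators of integral elements of $K_2(C)$ span the real Deligne cohomology. Hence there are at least $\gamma[K:\mathbb Q]$ independent integral elements, which is the lower bound in Beilinson's rank conjecture. We also prove Bloch's conjecture that the kernel of the norm $SK_1(C)\to K^\times$ is torsion. Both results follow from a local–global principle for real-valued reciprocity laws.

## 1. Introduction

Let $C$ be a smooth, projective, geometrically connected curve of genus $\gamma$ over a number field $K$ of degree $n$. Let $\mathcal C$ be a regular projective model over $\mathcal O_K$, and put
$$K_2^T(C)_{\rm int}=\ker\Big(\partial:K_2(K(C))\to\bigoplus_D k(D)^\times\Big).$$
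Here $D$ runs over the irreducible curves on $\mathcal C$ and $\partial$ is the tame symbol. This group does not depend on the model [LJ, Prop. 4.1]. The form $\eta(a,b)=\log|a|\,d\arg b-\log|b|\,d\arg a$ defines the regulator
$$\mathrm{reg}:K_2^T(C)_{\rm int}\to H^1(C(\mathbb C),\mathbb R)^-,$$
where $C(\mathbb C)$ is taken over all embeddings of $K$. The target has dimension $\gamma n$. Beilinson [Be1] conjectured that $\mathrm{reg}\otimes\mathbb R$ is an isomorphism.

**Theorem A.** *For every $C$ and $K$, the map $\mathrm{reg}\otimes\mathbb R$ is surjective. In particular, $K_2^T(C)_{\rm int}$ contains $\gamma[K:\mathbb Q]$ elements with non-zero regulator determinant.*

Let $SK_1(C)$ be the cokernel of the tame symbol $K_2(K(C))\to\bigoplus_{P\in C}K(P)^\times$. Let $V(C)$ be the kernel of the norm $SK_1(C)\to K^\times$. The next statement was conjectured by Bloch [Bl2, Remark 1.24].

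**Theorem B.** *For every $C$ and $K$, the group $V(C)$ is torsion.*

**Previous results.** The conclusion of Theorem A was known only for special curves.

- Bloch [Bl1] and Deninger [De] treated classes of elliptic curves with complex multiplication. Beilinson [Be2] treated modular curves, and hence elliptic curves over $\mathbb Q$.
- Dokchitser–de Jeu–Zagier [DJZ], Kühn–Müller [KM] and Nemoto–Yamauchi [NY] constructed elements on special families. Liu–de Jeu [LJ] found families of every genus with $\gamma$ independent integral elements.
- Brunault–de Jeu–Liu–Rodriguez Villegas [BJLR] reached the predicted rank for certain families of elliptic curves over non-abelian cubic and quartic fields.

Kühn and Müller stress that no systematic construction is known for a given curve. To my knowledge, for a general curve not even one element with non-zero regulator was known to exist. Towards Theorem B, Raskind [Ra] proved that $V(C)$ modulo torsion is divisible; see [Hi] for recent work.

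We prove nothing about injectivity of the regulator, finite generation or $L$-values. Our elements are not explicit.

**Method.** If either theorem failed, there would be an unexpected real-valued reciprocity law. We evaluate it on pairs of sections $f,g$ that meet only in points of small norm. This gives far more linear equations than unknowns.

We take $f$ much larger than $g$, so that such pairs can be counted with Hecke characters of the field cut out by $g$. A second moment transfers this information to the divisor of $f$. Averaging the equations then forces the law to be local, and we show that no such local law exists.

The averaging is inspired by Garland's vanishing method [Ga]. The use of small primes goes back to Bass–Tate [BT] and to index calculus. We also use Linnik's dispersion method, a large sieve in the style of Duke–Kowalski [DK], and the $W$-trick of Green–Tao [GT].

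## 2. A local–global principle

Put $d=2\gamma+3$. Let $S$ be a finite set of places containing the infinite places and those above primes $\le 4d$. Take it so large that the ring $\mathcal O$ of $S$-integers is principal and $X=\mathcal C\otimes\mathcal O$ is smooth. Let $K_S=\prod_{v\in S}K_v$, with module $|\cdot|_S$.

Fix a line bundle $\mathcal M$ of degree $4d$ and finitely many line bundles $\mathcal L_j$ of degree $d$ on $X$. Write $\Gamma(\mathcal N)=H^0(X,\mathcal N)$ and $\Gamma(\mathcal N)_S=\Gamma(\mathcal N)\otimes K_S$. A section $g$ is *primitive* if it vanishes identically on no fibre. Its divisor $D_g$ is then finite and flat over $\mathcal O$.

We use the resultant $\mathrm{Res}(f,g)$, which is the Deligne pairing, and the discriminant $\mathrm{Disc}(g)$. They are homogeneous polynomials whose coefficients generate the unit ideal of $\mathcal O$. For primitive $g$, they generate the norm of the ideal cut out by $f$ on $D_g$, and the discriminant of $D_g$, respectively.

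A *box* is a product of closed balls over $v\in S$. Let $\Omega\subset\Gamma(\mathcal M)_S$ and $\Omega'\subset\bigsqcup_j\Gamma(\mathcal L_j)_S$ be finite disjoint unions of boxes. Assume that $\mathbf f_v\mathbf g_v$ has reduced divisor for all $(\mathbf f,\mathbf g)\in\Omega\times\Omega'$ and $v\in S$.

Given $T,H>1$ and global sections $f\in\Gamma(\mathcal M)$, $g\in\Gamma(\mathcal L_j)$, we write $\mathbf f,\mathbf g$ for their *rescalings*. These are their $S$-adic images with the infinite components divided by $T$ and $H$ respectively.

Call $(f,g)$ *split* if the scheme $f\cap g=\{f=g=0\}$ is reduced and meets each fibre in at most one point, rational over the residue field. Then $f$ and $g$ are primitive, and their divisors are regular at the points of $f\cap g$.

A family of finite-dimensional subspaces $U_{\mathbf f}\subset C^0(\Omega')$, for $\mathbf f\in\Omega$, is *continuous* if it locally has a basis depending continuously on $\mathbf f$. The union of the unit balls is then compact.

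**Theorem 2.1.** *Let $U_{\mathbf f}\subset C^0(\Omega')$ and $U_{\mathbf g}\subset C^0(\Omega)$ be continuous families. Assume that they contain the constants, and contain $\log|\mathrm{Res}(\mathbf f,\cdot)|_S$ and $\log|\mathrm{Res}(\cdot,\mathbf g)|_S$ respectively. Let $R\in C^0(\Omega\times\Omega')$.*

*Suppose that for all $T,H$ there are real functions $a_f,b_g$ on the closed points of $X$, and elements $p_f\in U_{\mathbf f}$, $p_g\in U_{\mathbf g}$, such that*
$$\sum_{x\in f\cap g}a_f(x)+p_f(\mathbf g)=\sum_{x\in f\cap g}b_g(x)+p_g(\mathbf f)+R(\mathbf f,\mathbf g)\tag{2.1}$$
*for all split pairs with $(\mathbf f,\mathbf g)\in\Omega\times\Omega'$.*

*Then there is a continuous $\Theta$ with $\Theta(\mathbf f,\cdot)\in U_{\mathbf f}$ for all $\mathbf f\in\Omega$ and $(\Theta-R)(\cdot,\mathbf g)\in U_{\mathbf g}$ for all $\mathbf g\in\Omega'$.*

The proof occupies §§4–6.

## 3. Deduction of Theorems A and B

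### 3.1. Reciprocity laws give solutions of (2.1)

We take $\Omega,\Omega'$ to be unions of small boxes around finite sets $F,G$. Fix continuous $v$-adic metrics on the bundles. Let $U_{\mathbf f}$ consist of the functions
$$\mathbf g\mapsto c_j+\sum_{v\in S}\ \sum_{P\in\operatorname{div}\mathbf f_v}c_P\log\|\mathbf g_v(P)\|\qquad(\mathbf g\in\Gamma(\mathcal L_j)_S),$$
with real coefficients, where $P$ runs over closed points. Define $U_{\mathbf g}$ symmetrically, with one constant term.

These spaces contain the required resultant functions. They form continuous families if the boxes are small. Indeed, the non-archimedean terms are then constant on products of boxes, and the archimedean terms are linearly independent modulo locally constant functions.

Suppose we are given homomorphisms $\phi_P:K(P)^\times\to\mathbb R$ for the closed points $P$ of $C$. By Dirichlet's unit theorem, $K(P)^\times\otimes\mathbb R$ embeds in $\bigoplus_w\mathbb R$. So we can write $\phi_P=\sum_w c(P,w)\log|\cdot|_w$, summed over all places of $K(P)$. Put $\phi_f=\sum_P\operatorname{ord}_P(f)\phi_P$.

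Choose primitive reference sections $f_*$ of $\mathcal M$ and $g_*$ of each $\mathcal L_j$. Take their divisors on $C$ disjoint from each other and from those in $F\cup G$, and shrink the boxes so that this persists. With a suitable sign convention,
$$\sum_P\phi_P\big(\partial_P\{f/f_*,g/g_*\}\big)=\phi_f(g/g_*)-\phi_g(f/f_*)-\phi_{f_*}(g/g_*)+\phi_{g_*}(f/f_*).$$
The third term depends only on $g$, and the fourth only on $(f,j)$.

Let $(f,g)$ be split. Outside $S$, the section $g$ vanishes simply at one place of $\operatorname{div}f$ above each $x\in f\cap g$, and at no other place. The contribution of $g_*$ at the places outside $S$ depends only on $(f,j)$. Treating the second term in the same way, we obtain
$$\sum_P\phi_P\big(\partial_P\{f/f_*,g/g_*\}\big)=\sum_{x\in f\cap g}(a_f(x)-b_g(x))+p_f(\mathbf g)-p_g(\mathbf f)\tag{3.1}$$
with $p_f\in U_{\mathbf f}$ and $p_g\in U_{\mathbf g}$. Explicitly,
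$$p_g(\mathbf f)=\text{const}+\sum_{Q\in\operatorname{div}g}\sum_{w|S}c(Q,w)\log|\mathbf f/f_*|_w.\tag{3.2}$$

### 3.2. Proof of Theorem A

Let $Y$ be a compact Riemann surface of genus $\gamma$, with line bundles $\mathcal M,\mathcal L$ of degrees $4d,d$. For a real harmonic 1-form $\omega$, put
$$\langle a,b\rangle=\int_Y\eta(a,b)\wedge\omega=2\int_Y\log|a|\,d\arg b\wedge\omega .$$
The equality is integration by parts. This pairing is antisymmetric and vanishes if either argument is constant.

Put $R(f,g)=\langle f/f_*,g/g_*\rangle$. This is continuous on pairs of sections with reduced divisors, even where the two divisors meet. Indeed, $\log|f/f_*|$ varies continuously in $L^3$ and $d\arg(g/g_*)$ in $L^{3/2}$.

**Lemma 3.1.** *Let $\omega\neq0$. There are finite sets $F,G$ of sections, with $fg$ reduced for all $(f,g)\in F\times G$, for which the system*
$$R(f,g)=A(f)+\sum_{P\in\operatorname{div}f}c(f,P)\log\|g(P)\|-B(g)-\sum_{Q\in\operatorname{div}g}c(g,Q)\log\|f(Q)\|$$
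*has no real solution $(A,B,c)$.*

Solvability does not depend on the choice of $f_*,g_*$.

*Proof.* We first show:

$(*)$ *A bounded function $c$ on $Y$ whose sum over the divisors in $|\mathcal M|$ is constant is itself constant.*

By Riemann–Roch, $c$ has equal sums on linearly equivalent effective divisors of degree $\gamma+1$. Given $P,Q$ and an effective $E$ of degree $\gamma$, there is an effective $E'$ with $E'+Q\sim E+P$. Thus $c(E')=c(E)+c(P)-c(Q)$. Iteration and boundedness give $c(P)=c(Q)$.

Now suppose that all finite systems are solvable. By linear algebra, the system is then solvable on countable dense sets $F,G$ with all $fg$ reduced.

Let $f_0$ have reduced divisor. The functions $1$ and $\log\|g(P)\|$, for $P\in\operatorname{div}f_0$, are linearly independent on some finite subset of $G$ avoiding the zeros of $f_0$. By Cramer's rule, $A$ and $c(f,P)$ extend continuously near $f_0$. The same holds on the other side. So we have a continuous solution on all sections with reduced divisors, valid whenever the two divisors are disjoint.

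Suppose that $f$ and $g$ have exactly one common zero $P$. Replace $g$ by $g+th$ with $h(P)\ne0$, and let $t\to0$. The coefficient of $\log|t|$ gives $c(f,P)=c(g,P)$. Hence both equal $c(P)$ for a single continuous function $c$ on $Y$.

Replacing $g$ by $2g$ shows that $c(\operatorname{div}f)$ is independent of $f$. So $c$ is constant, by $(*)$. Weil reciprocity now gives $\langle f/f',b\rangle=0$ for all $f,f'$ and all $b=g/g'$.

Solve $dd^c\rho=d\arg b\wedge\omega$. The right side lies in $L^{3/2}$ and has integral zero, so $\rho$ exists and is continuous. By the Poincaré–Lelong formula, $\rho(\operatorname{div}f)=\rho(\operatorname{div}f')$. By $(*)$, $\rho$ is constant, so $d\arg b\wedge\omega=0$. But $d\arg(g/g')$ takes a dense set of values at a general point. Hence $\omega=0$, a contradiction. ∎

To prove Theorem A we may extend $K$. Indeed, the transfer on $K_2$ is compatible with tame symbols, so it preserves integrality, by model independence. On regulators it induces the trace, which is surjective. So assume that $K$ is totally complex.

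If the theorem fails, there are harmonic forms $\omega_v$ on $C(K_v)$ for $v\mid\infty$, not all zero, such that $\sum_v\langle\,,\rangle_v$ vanishes on the kernel of
$$\partial:K(C)^\times\otimes K(C)^\times\to\bigoplus_Dk(D)^\times .$$
As $\mathbb R$ is divisible, $\sum_v\langle\,,\rangle_v=\sum_D\phi_D\circ\partial_D$ for some homomorphisms $\phi_D$.

Use one bundle $\mathcal L$. Choose $F,G$ by Lemma 3.1 at a place where $\omega_v\neq0$. At each other place of $S$, give all members of $F$ the same component, and likewise for $G$.

For split pairs in small boxes, the tame symbol of $\{f/f_*,g/g_*\}$ is trivial on the fibres outside $S$. On each vertical curve above $S$ it is independent of $(f,g)$. So (3.1) gives (2.1) with
$$R=\sum_{v\mid\infty}\langle \mathbf f_v/f_*,\mathbf g_v/g_*\rangle_v .$$
This function is unaffected by rescaling. The conclusion of Theorem 2.1, restricted to $F\times G$, contradicts Lemma 3.1. ∎

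### 3.3. Proof of Theorem B

By transfer we may again extend $K$. It therefore suffices to show that $(P-O,a)\in SK_1(C)$ is torsion for $P,O\in C(K)$ and $a\in K^\times$.

If it is not, choose $\phi:SK_1(C)\to\mathbb R$ with $\phi(P-O,a)=1$. Choose $S$ so that $a$ is an $S$-unit. As $a$ is not a root of unity, $|a|_{v_0}\neq1$ for some $v_0\in S$. Put $\mathcal L_j=\mathcal L_0(jP-jO)$. Then $\phi_g(a)=j+c_0$ for non-zero $g\in\Gamma(\mathcal L_j)$, with $c_0$ constant.

Choose $\mathbf g,\mathbf g'\in\Gamma(\mathcal L_0)_S$ with reduced product. Since $\mathrm{Pic}^0_C(K_S)$ is compact, $\mathcal L_j\to\mathcal L_0$ along some sequence $j\to\infty$. Choose $\mathbf g_j,\mathbf g'_j\in\Gamma(\mathcal L_j)_S$ tending to $\mathbf g,\mathbf g'$ in the Picard bundle over $\mathrm{Pic}^d_C$.

Choose a finite set $F$ of sections with reduced divisors avoiding $\operatorname{div}(\mathbf g\mathbf g')$, with two further properties.

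- The functions $1$ and $\log\|\mathbf f_v(Q)\|$, for $v\in S$ and $Q\in\operatorname{div}(\mathbf g_v\mathbf g_v')$, are linearly independent on $F$. This is possible because the values $\mathbf f_v(Q)$ can be prescribed freely.
- $F$ contains a pair $\mathbf f_0,a\mathbf f_0$.

Put $\ell(p)=p(a\mathbf f_0)-p(\mathbf f_0)$. Let $G$ consist of the $\mathbf g_j,\mathbf g_j'$ for finitely many large $j$ in our sequence.

The left side of (3.1) is zero, and (3.2) gives $\ell(p_g)=j+c_0$. By the product formula, $\ell$ kills $\log|\mathrm{Res}(\cdot,\mathbf g)|_S$. We can therefore apply Theorem 2.1 to the families $U_{\mathbf f}$ and $U_{\mathbf g}\cap\ker\ell$, with
$$R=(j+c_0)\,\frac{\log|\mathrm{Res}(\mathbf f,\mathbf g)|_{v_0}}{d\log|a|_{v_0}}.$$
We obtain $\Theta$ with $\Theta(\mathbf f,\cdot)\in U_{\mathbf f}$, $\Theta(\cdot,\mathbf g)\in U_{\mathbf g}$ and $\ell(\Theta(\cdot,\mathbf g_j))=j+c_0$.

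For $\mathbf f\in F$ we have
$$\Theta(\mathbf f,\mathbf g_j)-\Theta(\mathbf f,\mathbf g'_j)=\sum_{v}\sum_{P'\in\operatorname{div}\mathbf f_v}c(\mathbf f,P')\log|(\mathbf g_j/\mathbf g'_j)(P')|_v .$$
The linear independence on $F$ persists uniformly for large $j$. So these values determine the logarithmic coefficients of $\Theta(\cdot,\mathbf g_j)$. Hence $j+c_0=\Lambda_j(c)$, where the $\Lambda_j$ are uniformly bounded linear forms on the fixed finite-dimensional space of vectors $c=(c(\mathbf f,P'))$.

Every finite set of these equations has a solution, so a single $c$ solves them all. Then $j+c_0$ is bounded, which is absurd. ∎

## 4. The fields cut out by sections

### 4.1. Conventions and standard results

Let $H\to\infty$ and $y=H^{1/200}$. Let $k$ be a large fixed integer, and define $T$ by $T^{dn}H^{4dn}=y^ke^{k/2}$. Put
$$\sigma(\mathbf f,\mathbf g)=\log|\mathrm{Res}(\mathbf f,\mathbf g)|_S+k/2,$$
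which lies in $[4,k-4]$ for large $k$.

Exponents written $H^{O(1)}$ never depend on $k$. We may therefore assume that $T$ is larger than all such quantities. Every $o(1)$ is uniform in the sections and points involved.

Hecke characters are unitary and trivial on the diagonal $\mathbb R_{>0}$. For a character $\chi$ of a field $L$, let $|\chi_\infty|$ be the norm of its differential at infinity. Put $Q(\chi)=|d_L|\,\mathrm N\mathfrak f(\chi)(1+|\chi_\infty|)$.

For fields $L$ of bounded degree we use three classical facts: the convexity bound for Hecke $L$-functions; the bound $\operatorname{res}_{s=1}\zeta_L\ll(\log 2|d_L|)^{O(1)}$; and the bound $Q^{O(1)}$ for the number of $\chi$ with $Q(\chi)\le Q$. We also use the following two theorems.

**(SW)** (Siegel–Walfisz for $K$; [Mi], see also [IK, Ch. 5].) For each $A$, and all characters $\xi$ of $K$ with $Q(\xi)\le(\log t)^A$,
$$\sum_{\mathrm Nv\le t}\xi(v)=1_{\xi=1}\operatorname{li}(t)+O_A(t(\log t)^{-A}).$$

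**(HI)** (Cohen; [Se, §13.1].) A thin subset of $K^s$ contains a proportion $O(H^{-1/2}\log H)$ of the integral points of size at most $H$.

Put $\Delta=(\log H)^{A(H)}$, where $A(H)\to\infty$. Let it grow so slowly that $\Delta=H^{o(1)}$ and that, for each fixed $A$, (SW) holds for $t\in[y,ey]$ and $Q(\xi)\le\Delta^A$ with error $O(y\Delta^{-A})$. Fixed powers of $\log H$ are then $\Delta^{o(1)}$.

Divide $[0,1)$ into $\lceil\Delta^4\rceil$ equal intervals. A *cell* is the set of primes $v$ of $K$ with $\log(\mathrm Nv/y)$ in one of them.

For a character $\chi$ of $L\supset K$, let $\lambda_\chi(v)$ be the sum of $\chi(\mathfrak p)$ over the primes $\mathfrak p\mid v$ of relative degree one. For a set $I$ of primes with norms in $[y,ey)$, put
$$A_I(\chi)=y^{-1}\sum_{v\in I}\lambda_\chi(v).$$

Fix a large constant $c$, independent of $k$. A *pair* $(L,\chi)$ will have $[L:K]=d$ and $Q(\chi)\le H^c$. Two pairs are *linked* if their characters agree after base change to some compositum of the two fields.

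### 4.2. Characters with large prime sums

**Lemma 4.1.** *There is an $r$, independent of $k$, with the following property. For any family of $H^{O(1)}$ pairs, each linked to $O(1)$ members of the family,*
$$\sum|A_I(\chi)|^{2r}\le\Delta^{o(1)}.$$
*This applies in particular to all pairs with a given $L$.*

*Proof.* Extend $\lambda_\chi$ completely multiplicatively to the ideals $\mathfrak m$ of $K$ whose prime factors have norm $>d^4$. For unlinked $\chi,\chi'$, consider the series $\sum\lambda_\chi\overline{\lambda_{\chi'}}(\mathfrak m)\mathrm N\mathfrak m^{-s}$. It is a product of entire Hecke $L$-functions, one for each factor of $L\otimes_KL'$, times an Euler product that is $H^{O(1)}$ on $\operatorname{Re}s\ge3/4$.

With $Y=y^r$, shifting the contour gives
$$\sum_{\mathfrak m}\lambda_\chi\overline{\lambda_{\chi'}}(\mathfrak m)e^{-\mathrm N\mathfrak m/Y}\ll Y^{3/4}H^{O(1)}.$$
For linked pairs the sum is trivially $\ll Y(\log Y)^{O(1)}$. For large $r$, this Gram matrix therefore has norm $Y\Delta^{o(1)}$.

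Finally, $(yA_I(\chi))^r=\sum c_{\mathfrak m}\lambda_\chi(\mathfrak m)$, with bounded $c_{\mathfrak m}$ supported on $\mathrm N\mathfrak m\ll Y$. The bound follows by duality. The last assertion holds because norm groups have bounded index. ∎

**Lemma 4.2.** *For each pair $(L_1,\chi_1)$ there are a Galois extension $E/K$ of bounded degree and a set of $O(1)$ characters $\xi$ of $K$ with the following property. If $(L,\chi)$ is linked to $(L_1,\chi_1)$ and $L\cap E=K$, then $\chi=\xi\circ N_{L/K}$ for one of these $\xi$.*

*Proof.* View Hecke characters as characters of Weil groups, so that base change is restriction [Ta]. The field $E$ will contain the Galois closure $\tilde L_1$.

If such a pair $(L,\chi)$ exists, evaluating on the ideles of $L_1$ shows that $\chi_1^d$ comes from $K$. So on $W_{\tilde L_1}$, the ratios of the conjugates of $\chi_1$ have order dividing $d$. Their common kernel is $W_E$ for a Galois extension $E$ of bounded degree, and $\chi_1|_{W_E}$ is invariant under $W_K$.

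If $L\cap E=K$, then $W_K=W_EW_L$. The formula $\xi(ab)=\chi_1(a)\chi(b)$, for $a\in W_E$ and $b\in W_L$, defines a character extending $\chi$. It also extends $\chi_1|_{W_E}$, which leaves at most $[E:K]$ possibilities. ∎

Let $W$ generate the product of the primes $v\notin S$ with $\mathrm Nv\le\log\log H$. Since $\mathrm Nv>4d$, we can fix residue classes modulo $W$ in $\Gamma(\mathcal M)$ and in each $\Gamma(\mathcal L_j)$ so that $f\cap g$ has no point above $W$.

Let $\mathcal F$ and $\mathcal G_0$ be the sets of sections in these classes with $\mathbf f\in\Omega$ and $\mathbf g\in\Omega'$. By counting lattice points, $\mathcal G_0$ is equidistributed modulo every ideal prime to $W$ of norm $\le H^{1/4}$. This holds with relative error $O(H^{-1/2})$, and simultaneously in boxes of side $\Delta^{-O(1)}$. We write $d\mathbf g$ for the limiting probability measure on $\Omega'$.

**Lemma 4.3.** *There is a set $\mathcal E\ni1$ of $\Delta^{O(1)}$ characters of $K$, with $Q(\xi)=H^{O(1)}$, such that all but a proportion $O(y^{-4})$ of $g\in\mathcal G_0$ satisfy the following.*

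*(a) The divisor of $g$ on $C$ is a single closed point, with residue field $L_g$.*

*(b) If $Q(\chi)\le H^c$ and $|A_I(\chi)|>\Delta^{-4k}$ for some cell $I$, where $\chi$ is a character of $L_g$, then $\chi=\xi\circ N$ with $\xi\in\mathcal E$.*

*(c) $A_I(\xi\circ N_{L_g/K})=A_I(\xi)+O(y^{-1/3})$ for all $\xi\in\mathcal E$ and all cells $I$.*

*Proof.* The universal point of $\operatorname{div}g\times\operatorname{div}g'$ is a vector bundle over $C\times C$, hence irreducible. By (HI), $K[\operatorname{div}g]\otimes K[\operatorname{div}g']$ is a field for all but a proportion $H^{-1/3}$ of the pairs $(g,g')$. This gives (a). It also shows that a given field $K'\supsetneq K$ embeds in $L_g$ with probability at most $H^{-1/6}$.

Among the pairs having $|A_I(\chi)|>\Delta^{-4k}$ for some cell, take a maximal pairwise unlinked family. By Lemma 4.1 it has $\Delta^{O(1)}$ members, and every such pair is linked to a member. Apply Lemma 4.2 to each member, and discard the $g$ for which $L_g$ meets one of the resulting fields $E$ non-trivially. This gives (b).

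For (c), count the rational zeros of $g$ modulo $v$, taking the count to be $0$ if $g\equiv0$. It is bounded, and has mean $1+O(y^{-1/2})$ by Weil's bound. It equals the number of degree-one primes above $v$, apart from $O(1)$ primes $v$ in our range. Any thirty of these counts are independent up to $O(H^{-1/2})$. So the thirtieth moment of the centred sum twisted by $\xi$ is $O(y^{15})$. A deviation of $y^{2/3}$ thus has probability $O(y^{-5})$. Now sum over $\xi$ and $I$. ∎

### 4.3. The family of sections

Let $B$ be a large constant. Call the prime-to-$S$ conductor of a character in $\mathcal E$ *exceptional* if its norm exceeds $\Delta^B$. A non-zero ideal of $\mathcal O$ is *admissible* if no exceptional ideal divides it.

Let $\mathcal P$ be the set of primes $v$ with $\mathrm Nv\in[y,ey)$ prime to the norms of all exceptional ideals. Only $\Delta^{O(1)}$ primes of this range are omitted. Put
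$$\Sigma=\bigcup_{v\in\mathcal P}X(\mathbb F_v),\qquad\tau_x=\log\frac{\mathrm Nx}{y},\qquad m(x)=\frac{\log y}{\mathrm Nx},\qquad\pi(x)=\frac{m(x)}{\mathrm Nx}.$$
Then $\pi$ has total mass $1+o(1)$. We write $v_x$ for the prime below $x$.

Let $\mathcal G$ be the set of primitive $g\in\mathcal G_0$ that satisfy (a)–(c) and have $W\,\mathrm{Disc}(g)$ admissible. Let $\Sigma_g$ be the set of points of $\Sigma$ that are regular points of $D_g$. We identify them with degree-one primes of $L_g$. By (c), the image of $m|_{\Sigma_g}$ under $\tau$ tends to Lebesgue measure on $[0,1]$.

Let $Z\subset\Sigma$ consist of at most two points, in distinct fibres. Put
$$\mathcal G_0(Z)=\{g\in\mathcal G_0:g|_Z=0\},\qquad\mathcal G(Z)=\{g\in\mathcal G:Z\subset\Sigma_g\}.$$

**Lemma 4.4.** *(i) Let $\Phi$ be a polynomial of degree $\le20d$ whose coefficients generate the unit ideal. If $B$ is large, then for random $g,g'\in\mathcal G_0(Z)$ the probability that an exceptional ideal divides $W\Phi(g,g')$ is $O(\Delta^{-1})$.*

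*(ii) $\mathcal G(Z)$ has relative size $1-o(1)$ in $\mathcal G_0(Z)$. Hence its rescalings are equidistributed for $d\mathbf g$, and*
$$|\mathcal G(Z)|=(1+o(1))\,|\mathcal G|\prod_{x\in Z}\mathrm Nx^{-1}.$$

*Proof.* (i) Suppose that a polynomial of bounded degree vanishes modulo $\mathfrak c$ at a proportion $\epsilon=\Delta^{-O(1)}$ of the integer points of $[1,y]^s$. We claim that some positive integer $a\ll\epsilon^{-O(1)}$ kills its coefficients modulo $\mathfrak c$.

For $s=1$, some interval of length $O(1/\epsilon)$ contains more zeros than the degree, and we take $a$ to be a Vandermonde determinant. In general, apply this in the first variable, fix $a$ by the pigeonhole principle, and apply induction to each coefficient.

Take $\epsilon=(\Delta|\mathcal E|)^{-1}$. Let $N$ be the norm of $W\prod_{x\in Z}v_x$, times a fixed integer that is small at the finite places of $S$. Translation by $Nt$, with $t\in[1,y]^s$, changes the distribution of $(g,g')$ by $O(H^{-1/2})$.

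Suppose that an exceptional $\mathfrak c$ divides $W\Phi$ with probability $>2\epsilon$. Then the claim applies to some polynomial $W\Phi((g,g')+Nt)$, and gives $\mathfrak c\mid aWN^{20d}$. Since $\mathfrak c$ is prime to each $\mathrm Nv_x$, we get $\mathrm N\mathfrak c\le\Delta^{O(1)}$ with an exponent independent of $B$. This is a contradiction for large $B$.

(ii) In $\mathcal G_0(Z)$, conditions (a)–(c) fail with probability $O(y^{-2})$, and regularity at $Z$ fails with probability $O(1/y)$. Admissibility is covered by (i).

It remains to check primitivity. For $v\nmid W$ with $\mathrm Nv\le y^2$, the probability that $g\equiv0\bmod v$ is $O(\mathrm Nv^{-3})$. For larger $v$, the non-zero multiples of $v$ form a proportion $\ll\Delta\,\mathrm Nv^{-4}$ of $\mathcal G_0$, since $\Gamma(\mathcal L_j)$ has rank at least $4$. Both contributions sum to $o(1)$ in $\mathcal G_0(Z)$. ∎

## 5. Pairs meeting only in small points

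A *factorization* of $(f,g)\in\mathcal F\times\mathcal G$ is a tuple $(x_1,\dots,x_k)\in\Sigma^k$, in distinct fibres, such that $f\cap g$ is reduced and equal to $\{x_1,\dots,x_k\}$. The pair is then split, and
$$\tau_{x_1}+\dots+\tau_{x_k}=\sigma(\mathbf f,\mathbf g).\tag{5.1}$$

**Weights.** For $g\in\mathcal G$ and $v\notin S$, let $\epsilon_v=\prod(1-1/\mathrm N\mathfrak p)$, over the primes of $L_g$ above $v$. Let $\epsilon'_v$ be the same product over the closed points of $D_g$ above $v$, except that $\epsilon'_v=1$ for $v\mid W$. With $\zeta_{L,S}$ the zeta function without the Euler factors above $S$, put
$$\kappa_g=(\log y)^{k-2}\operatorname{res}_{s=1}\zeta_{L_g,S}\prod_{v\mid W\mathrm{Disc}(g)}\epsilon_v/\epsilon_v'\ \le\ \Delta^{o(1)}.$$

Let $Z=\{x,z\}$, $g\in\mathcal G(Z)$ and $\psi\in C^0(\Omega'\times[0,1]^k)$. Define
$$w_g(f)=\kappa_g\sum\psi(\mathbf g,\tau_{x_1},\dots,\tau_{x_k}),$$
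summed over the factorizations of $(f,g)$ with $x_1=x$ and $x_2=z$. Thus $|w_g|\le\Delta^{o(1)}$.

**Slices.** Call $f_1\in\mathcal F$ *interior* if the ball of radius $1/\log H$ about $\mathbf f_1$ lies in $\Omega$. Given such an $f_1$, let $g_0$ be either the constant section $1$, or an element of $\mathcal G$ such that $(f_1,g_0)$ has a factorization. In the second case call the points of $f_1\cap g_0$ *special*. The *slice* is
$$\mathcal S=\{f=f_1+Wg_0h:\ \|\mathbf f-\mathbf f_1\|\le1/\log H\}\subset\mathcal F,$$
where $h$ runs over global sections of the appropriate bundle. As $T$ is large, $h$ is equidistributed modulo every ideal of norm $H^{O(1)}$.

Let $\mathcal S(Z)$ be the set of $f\in\mathcal S$ vanishing on $Z$. Put
$$\psi^\flat(\mathbf g,t_1,t_2)=\int_{t_1+\dots+t_k=\sigma(\mathbf f_1,\mathbf g)}\psi(\mathbf g,t)\,dt_3\cdots dt_{k-1},\qquad\psi_g^\flat=\psi^\flat(\mathbf g,\tau_x,\tau_z).$$

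**Proposition 5.1.** *The following hold uniformly for $\psi$ in compact sets.*

*(a) If $g_0=1$, then $\mathbb E_{f\in\mathcal S(Z)}w_g(f)=\psi^\flat_g+o(1)$ for every $g\in\mathcal G(Z)$.*

*(b) Let $g_0\in\mathcal G$. Suppose that $z\notin D_{g_0}$, and that $x$ is either special or not on $D_{g_0}$. Then for all bounded real numbers $\beta_g$,*
$$\mathbb E_{f\in\mathcal S(Z)}\Big|\mathbb E_{g\in\mathcal G(Z)}\,\beta_g\big(w_g(f)-\psi_g^\flat\big)\Big|^2=o(1).$$

We first work in the single field $L=L_g$. Let $\mathcal O_L$ be the integral closure of $\mathcal O$ in $L$. Let $\mathfrak a$ be the module of sections of $\mathcal M$ on $\operatorname{Spec}\mathcal O_L$ vanishing at $x$ and $z$. Let $\mathfrak q$ be an admissible ideal of norm $\le H^{20dn}$, divisible by $Wv_xv_z\mathrm{Disc}(g)$.

For $u\in\mathfrak a$, define $\tilde w_g(u)$ like $w_g$, but summing over all $x_3,\dots,x_k\in\Sigma_g$ prime to $\mathfrak q$ with $u\mathcal O_L=x_3\cdots x_k\mathfrak a$. Let $\mathcal B_g$ be the set of $u\in\mathfrak q\mathfrak a$ whose rescaling has norm $\le\Delta^{-3}$ at every place above $S$.

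**Lemma 5.2.** *Let $f\in\mathcal S(Z)$ restrict to $u_0\in\mathfrak a$. Put $\rho_g(f)=\prod_{v\mid\mathfrak q}\epsilon_v'^{-1}$ if $u_0\mathfrak a^{-1}$ is prime to $\mathfrak q$, and $\rho_g(f)=0$ otherwise. Then*
$$\mathbb E_{u\in\mathcal B_g}\tilde w_g(u_0+u)=\rho_g(f)\,(\psi_g^\flat+o(1)).$$

*Proof.* We may assume that $\psi\ge0$. We may also assume that $\mathfrak b=u_0\mathfrak a^{-1}$ is prime to $\mathfrak q$, since otherwise both sides vanish. Put $Y=\mathrm N\mathfrak b$, so that $\log(Y/y^{k-2})=\sigma(\mathbf f,\mathbf g)-\tau_x-\tau_z$.

The elements $u_0+u$ are those $tu_0\in\mathfrak a$ with $t\equiv1\bmod\mathfrak q$ and $t\in\mathcal V$. Here $\mathcal V\subset L_S^\times$ is a product of discs about $1$ of radii $\asymp\Delta^{-3}$. Normalize Haar measure on $L_S$ so that $\mathcal O_L$ has covolume $1$. The lattice defining $\mathcal B_g$ has covering radius $H^{O(1)}$, so
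$$|\mathcal B_g|=(1+o(1))\,Y\operatorname{vol}(\mathcal V)/\mathrm N(\mathfrak q\mathcal O_L).\tag{5.2}$$

Let $\mathcal A$ be the idele class group of $L$ modulo the units outside $S$ that are $\equiv1\bmod\mathfrak q$. It is locally isomorphic to $L_S^\times$, and $\mathcal V$ embeds in it by the product formula. Write $\mathcal A=\mathbb R\times\mathcal A^1$, where the first coordinate is the logarithm of the module. The class number formula gives
$$\operatorname{vol}(\mathcal A^1)=\operatorname{res}_{s=1}\zeta_{L,S}\cdot\mathrm N(\mathfrak q\mathcal O_L)\prod_{v\mid\mathfrak q}\epsilon_v.\tag{5.3}$$
Put $\theta=\operatorname{vol}(\mathcal V)/\operatorname{vol}(\mathcal A^1)$. We must count the tuples for which the class of $\mathfrak b/(x_3\cdots x_k)$ lies in $\mathcal V$.

Sandwich $1_{\mathcal V}$ between smooth functions, changing the archimedean radii by factors $1\pm O(1/\log H)$. Restrict each $x_i$ to lie above a cell $I_i$, from which we omit the primes dividing $\mathfrak q$ or not in $\mathcal P$. The first coordinate in $\mathcal A$ then varies by $O(\Delta^{-4})$. So we may treat it as constant, at the cost of a slightly wider sandwich. We may also treat $\psi$ as constant on each tuple of cells.

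Now expand in characters of $\mathcal A^1$. By Lemma 4.3(c), the trivial character contributes a Riemann sum equal to
$$(\psi_g^\flat+o(1))\,\theta\,Y(\log y)^{2-k}.\tag{5.4}$$

For every $A$, the Fourier coefficient at $\chi$ is
$$\ll_A\theta\Delta^3(1+|\chi_\infty|/\Delta^4)^{-A}.$$
It vanishes unless the conductor of $\chi$ above $S$ has norm $\Delta^{O(1)}$. Characters with $|\chi_\infty|>H$ are therefore negligible, and the others have $Q(\chi)\le H^c$. If $|\chi_\infty|>\Delta^5$, the coefficient gains a factor $\Delta^{-4k}$.

We claim that $A_{I_3}(\chi)\ll\Delta^{-4k}$ if $\chi\ne1$ and $|\chi_\infty|\le\Delta^5$. Omitting $\Delta^{O(1)}$ primes from a cell has no effect on this. By Lemma 4.3(b), we need only consider $\chi=\xi\circ N$ with $1\neq\xi\in\mathcal E$.

The prime-to-$S$ conductor of this $\xi$ divides $\mathfrak q$. Indeed, at $v\nmid\mathfrak q$ the field $L$ is unramified, so the norm is surjective on units. At $v\mid\mathfrak q$, the character $\xi^d$ kills the $d$-divisible group $1+\mathfrak q\mathcal O_v$. Since $\mathfrak q$ is admissible, this conductor has norm at most $\Delta^B$. Thus $Q(\xi)=\Delta^{O(1)}$, and the claim follows from (SW) and Lemma 4.3(c).

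For $k\ge2r+3$, Lemma 4.1 and Hölder's inequality give
$$\sum_\chi\prod_{i\ge4}|A_{I_i}(\chi)|\le\Delta^{o(1)}.$$
Summed over all tuples of cells, the non-trivial characters thus contribute at most
$$\theta y^{k-2}\Delta^{4(k-2)+3-4k+o(1)}=\theta y^{k-2}\Delta^{-5+o(1)}.$$
This is absorbed in the error of (5.4). Multiply (5.4) by $\kappa_g/|\mathcal B_g|$ and use (5.2) and (5.3). ∎

*Proof of Proposition 5.1.* We prove (b) by expanding the square into pairs $g,g'$. Put
$$r_0=\mathrm{Res}(g,g')\mathrm{Res}(g,g_0)\mathrm{Res}(g',g_0),\qquad\mathfrak q=Wv_xv_z\,\mathrm{Disc}(g)\mathrm{Disc}(g')\,r_0 .$$

*Step 1: discarding pairs.* We may assume the following.

- The three rescaled resultants have absolute value $\ge\Delta^{-1}$ at all places of $S$.
- $\mathfrak q$ is admissible.
- Neither $g$ nor $g'$ vanishes at a special point other than $x$.

The first condition fails with probability $O(\Delta^{-\epsilon})$ for some fixed $\epsilon>0$, by the usual bound for sublevel sets of polynomials. The second fails with probability $O(\Delta^{-\epsilon})$ by the first and Lemma 4.4(i), which applies because $g_0$ is primitive. The third fails with probability $O(1/y)$. Since the weights are $\Delta^{o(1)}$, the discarded pairs contribute $o(1)$.

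*Step 2: replacing $w_g$ by $\tilde w_g$.* The two weights can differ only in two cases. Either $f$ vanishes at one of the $O(1)$ points of $\Sigma_g\setminus Z$ above $\mathfrak q$. Or $f|_{D_g}$ has two zeros, counted with multiplicity, above a single $v\in\mathcal P$ with $v\nmid\mathfrak q$. At such a $v$, the section $g_0$ is a unit on $D_g$, so the probability is $O(y^{-2})$ for each $v$. The total probability is $O(1/y)$, which is negligible.

*Step 3: independent shifts.* Let $u\in\mathcal B_g$. The discriminant multiplies $\mathcal O_L$ into $\mathcal O(D_g)$, and $r_0$ is divisible by $g_0g'$ on $D_g$. Hence $u$ is the restriction of some $f_u=g_0g'h$ with $h$ divisible by $Wv_xv_z$. The lift from $D_g$ to $X$ exists because line bundles of degree $d$ have no $H^1$.

By Step 1, the rescaled values of $h$ on $D_g$ are $O(\Delta^{-1})$ at all places of $S$. They have an $S$-adic lift of the same size. By strong approximation, we can correct $h$ by a multiple of $Wv_xv_zg$ so that it is within $\Delta^{-1}$ of this lift at the finite places of $S$, and within $H^{O(1)}$, before rescaling, at the infinite places. Thus we may take $\|\mathbf f_u\|\ll\Delta^{-1}$.

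Translation by $f_u$ changes the uniform measure on $\mathcal S(Z)$ by $\Delta^{-1+o(1)}$ in total variation. It adds $u$ to $f|_{D_g}$ and does not change $f|_{D_{g'}}$. Do the same with $g$ and $g'$ exchanged, and average over both shifts. Lemma 5.2 gives
$$\mathbb E_f\,w_gw_{g'}=\mathbb E_f(\rho_g\rho_{g'})\,\big(\psi^\flat_g\psi^\flat_{g'}+o(1)\big)+o(1),$$
and the analogous formula for $\mathbb E_f w_g$.

*Step 4: local densities.* The expectations of $\rho_g\rho_{g'}$ and $\rho_g$ factor over the primes $v\mid\mathfrak q$, up to $1+o(1)$. At $v\mid W$ the factor is $1$.

At $v_x$ and $v_z$, the condition is that $f$ meets the divisors transversally at the marked point and nowhere else in the fibre. The factor is $1+O(1/y)$. This includes the case where $x$ is special: then $df=df_1+Wh(x)\,dg_0$ with $df_1,dg_0$ independent, so at most one value of $h(x)$ violates transversality to $D_g$.

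At any other $v$, the section $f$ is non-zero at the points of $D_g\cup D_{g'}$ lying on $D_{g_0}$. Its values at the remaining points are independent and uniform, by Riemann–Roch. So the factor is $1$ if $v\nmid r_0$, and lies between $1$ and $1+O(1/\mathrm Nv)$ otherwise.

Consequently
$$\mathbb E_f(w_g-\psi^\flat_g)(w_{g'}-\psi_{g'}^\flat)\ll\mathfrak S-1+o(\mathfrak S),\qquad\mathfrak S=\prod_{v\mid r_0,\ v\nmid W}\Big(1+\frac{O(1)}{\mathrm Nv}\Big).$$

It remains to show that $\mathfrak S$ has mean $1+o(1)$. Put $z_0=\log H/\sqrt{\log\log H}$. There are $O(\log H/\log\log H)$ primes of norm $>z_0$ dividing $r_0$, and they contribute $1+o(1)$. The primes of norm $\le z_0$ have product $H^{o(1)}$. So on $\mathcal G_0(Z)^2$ they divide $r_0$ independently, up to a factor $1+o(1)$, each with probability $O(1/\mathrm Nv)$. Finally, $\sum_{v\nmid W}\mathrm Nv^{-2}=o(1)$. This proves (b).

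For (a), take $\mathfrak q=Wv_xv_z\mathrm{Disc}(g)$, which is admissible by the definition of $\mathcal G$. Repeat Steps 2–4 without $g'$ and $g_0$. Now $\mathbb E_f\rho_g=1+o(1)$. ∎

## 6. Proof of Theorem 2.1

### 6.1. Reduction to a compactness statement

Impose (2.1) only on the pairs in $\mathcal F\times\mathcal G$ that have a factorization, and regard $b_g$ as a function on $\Sigma_g$. The *size* of a solution is
$$\max_{g\in\mathcal G}\max(\|b_g\|_\infty,\|p_g\|_\infty).$$
Three operations preserve solutions; the second does so by (5.1).

- **(O1)** Add one function of $x$ to all $a_f$ and all $b_g$.
- **(O2)** For one $g$, subtract $\alpha+\beta\tau_x$ from $b_g(x)$ and add $k\alpha+\beta\sigma(\cdot,\mathbf g)$ to $p_g$. Or do the same for one $f$.
- **(O3)** Subtract $\Theta(\mathbf f,\cdot)$ from every $p_f$ and $\Theta(\cdot,\mathbf g)$ from every $p_g$, provided these lie in $U_{\mathbf f}$ and $U_{\mathbf g}$.

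**Proposition 6.1.** *Suppose that along a sequence $H\to\infty$ we have solutions of size $\le1$ with $\lambda_HR$ in place of $R$, where $\lambda_H\to\lambda$. Then, along a subsequence, there is a continuous $\Theta$ with $\Theta(\mathbf f,\cdot)\in U_{\mathbf f}$ such that, after operations (O1) and (O2),*
$$b_g=o(1),\qquad p_g=(\Theta-\lambda R)(\cdot,\mathbf g)+o(1)$$
*uniformly for $g\in\mathcal G$.*

This implies Theorem 2.1. Choose a solution whose size $M$ is within $1$ of the infimum, and divide it by $M+1$. Apply the proposition with $\lambda_H=1/(M+1)$, along a subsequence where this converges. By density and continuity, $(\Theta-\lambda R)(\cdot,\mathbf g)\in U_{\mathbf g}$ for all $\mathbf g\in\Omega'$.

If $\lambda=0$, then $M\to\infty$, and (O3) produces a solution of the original system of size $o(M)$. This contradicts the choice of $M$. So $\lambda>0$, and $\Theta/\lambda$ is the required function.

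We now prove Proposition 6.1.

### 6.2. Test functions

Let $J$ be the density of a sum of $k-2$ independent uniform variables on $[0,1]$. Let $\vartheta$ be a smooth probability density supported in $[1/3,2/3]$. For $|u|\le1/3$ and $\sigma=\sigma(\mathbf f_1,\mathbf g)$, put
$$\psi_u(\mathbf g,t)=\frac{\vartheta(t_2-u)}{J(\sigma-t_1-t_2)}.$$
These functions form a compact family. For fixed $\mathbf g$ and $t_1$, the function $\psi_u$ is a probability density on the hyperplane $t_2+\dots+t_k=\sigma-t_1$.

The sum of its $k-1$ marginal densities has the form
$$E(\tau;\sigma,t_1,u)=\vartheta(\tau-u)+\tilde\vartheta(\tau,\sigma-t_1-u),$$
with $\tilde\vartheta$ continuous. The second term depends on $t_1$ and $u$ only through their sum.

**Lemma 6.2.** *Let $a$ be a uniformly bounded function on a set $\Pi\subset\Sigma$ whose $\tau$-values are $o(1)$-dense in $[0,1]$. Suppose that*
$$a(x)+G_1(u)+G_2(\tau_x+u)=o(1)\qquad(x\in\Pi,\ |u|\le1/3),$$
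*where $G_1$ is uniformly bounded and uniformly Lipschitz. Then $a(x)=\alpha+\beta\tau_x+o(1)$ for some bounded $\alpha,\beta$.*

*Proof.* Comparing two equations gives
$$a(x)-a(x')=G_1(u+\tau_x-\tau_{x'})-G_1(u)+o(1)$$
whenever both arguments are in range. So the increments of any uniform limit of $G_1$ are independent of $u$, and that limit is affine. The claim follows for $|\tau_x-\tau_{x'}|\le1/3$, and in general by chaining. ∎

Write $\mathbb E$ and $\mathbb E^x$ for averages over $\mathcal G$ and $\mathcal G(\{x\})$. By (O1) we may assume that $\mathbb E^xb_g(x)=0$ for all $x$, and that the size is at most $2$. Define
$$\Psi_g(\mathbf f,t,u)=\lambda R(\mathbf f,\mathbf g)+p_g(\mathbf f)+\sum_{z\in\Sigma_g}m(z)b_g(z)E(\tau_z;\sigma(\mathbf f,\mathbf g),t,u).$$
These functions are uniformly bounded and equicontinuous.

By Lemma 4.4(ii), for any signs $\varepsilon_x$ the function
$$g\mapsto\sum_x\pi(x)\varepsilon_x\big(\mathrm Nx\cdot1_{x\in\Sigma_g}-1\big)$$
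has second moment $o(1)$. Hence $\sum_x\pi(x)|\mathbb E^x\Psi_g-\mathbb E\Psi_g|=o(1)$ at each argument. By equicontinuity, all $x$ outside a set of $\pi$-mass $o(1)$ satisfy
$$\|\mathbb E^x\Psi_g-\mathbb E\Psi_g\|_\infty=o(1).$$
Call these points *ordinary*. For every $x\in\Sigma$, put
$$\delta(x,\mathbf f)=(\mathbb E^x-\mathbb E)\Psi_g(\mathbf f,\tau_x,0).$$
This is bounded, equicontinuous in $\mathbf f$, and $o(1)$ for ordinary $x$.

### 6.3. Averaging over $g$

Fix a slice $\mathcal S$ with $g_0\in\mathcal G$. For $f\in\mathcal S$, let $\Sigma(f)$ be the set of zeros of $f$ in $\Sigma$. Each fibre contains $O(1)$ of them.

Vanishing at points off $D_{g_0}$ in different fibres is asymptotically pairwise independent. So for any bounded $\beta$ chosen independently of $f$, Chebyshev's inequality gives
$$\sum_{z\in\Sigma(f)}m(z)\beta(z)=\sum_{z\in\Sigma}\pi(z)\beta(z)+o(1)\tag{6.1}$$
with probability $1-o(1)$. This remains true conditionally on $f(x)=0$.

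For $x\in\Sigma(f)$, define a measure $\mu_{f,x}$. It gives mass $\kappa_g\,\mathrm Nx\log y/|\mathcal G|$ to each $g\in\mathcal G$ together with a factorization of $(f,g)$ having $x_1=x$. It is symmetric in $x_2,\dots,x_k$.

Fix $\psi$, and a bounded function $\beta(g,z)$ chosen independently of $f$. Conditionally on $f(x)=0$, the following hold with probability $1-o(1)$:
$$\int\psi\,\alpha(x_2)\,d\mu_{f,x}=\sum_{z\in\Sigma(f)}m(z)\alpha(z)\int\psi^\flat(\mathbf g,\tau_x,\tau_z)\,d\mathbf g+o(1)\tag{6.2}$$
simultaneously for all functions $|\alpha|\le1$, and
$$\int\psi\,\beta(g,x_2)\,d\mu_{f,x}=\mathbb E^x\sum_{z\in\Sigma_g}m(z)\beta(g,z)\psi^\flat(\mathbf g,\tau_x,\tau_z)+o(1).\tag{6.3}$$

To see this, split the integrals according to $x_2=z$. By Lemma 4.4(ii), each part is $(1+o(1))m(z)$ times an average of the weights $w_g(f)$ over $\mathcal G(\{x,z\})$. The $O(1)$ points $z$ that are special or lie in the fibre of $x$ are negligible.

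For the other $z$, Proposition 5.1(b) replaces $w_g$ by $\psi_g^\flat$. The sum of the absolute errors has expectation $o(\sum_z\pi(z))=o(1)$. This gives (6.2), even when $\alpha$ depends on $f$. For (6.3), apply (6.1) and interchange the sums over $g$ and $z$.

Call $x$ *good for $f$* if (6.2) and (6.3) hold for all $\psi$, with both of the choices
$$\beta=b_g(z)\qquad\text{and}\qquad\beta=b_g(x)+p_g(\mathbf f_1)+\lambda R(\mathbf f_1,\mathbf g).$$
Here and below, "for all" continuous test functions means that the errors are at most $1/\ell$ for the first $\ell$ members of a fixed dense sequence, where $\ell\to\infty$ slowly. The estimates then hold uniformly on compact sets of test functions.

For $\varphi\in C^0(\Omega')$, put
$$\Xi_\varphi(x,\mathbf f,u)=\mathbb E^x\,\varphi(\mathbf g)\big[b_g(x)+\Psi_g(\mathbf f,\tau_x,u)\big].$$
By Markov's inequality, every slice contains an $f$ with the following properties. Fix such an $f$ for each slice.

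1. All special points are good for $f$.
2. The set $\Pi$ of good ordinary points satisfies $m(\Sigma(f)\setminus\Pi)=o(1)$.
3. Formula (6.1) holds for all continuous functions of $\tau_z$ and all functions $\Xi_\varphi(z,\mathbf f_1,0)$.

Use (O2) on $f$ to minimize $\|a\|=\max_\Pi|a_f|$. Let $x$ be good. By (6.2), the tuples with some $x_i\notin\Pi$, $i\ge2$, have $\mu_{f,x}$-mass $o(1)$. Discard them.

The values of $\mathbf g$ among the remaining tuples are $o(1)$-dense in $\Omega'$. So (2.1), and the compactness of the unit balls of the $U_{\mathbf f}$, give
$$\|p_f\|_\infty\ll1+\|a\|+|a_f(x)|.$$

Now integrate (2.1) against $\varphi\psi_u\,d\mu_{f,x}$ over the remaining tuples. By (6.2), (6.3) and the symmetry in $x_2,\dots,x_k$,
$$\begin{aligned}\int\varphi(\mathbf g)\Big[a_f(x)+\sum_{z\in\Pi}m(z)a_f(z)E(\tau_z;\sigma,\tau_x,u)+p_f(\mathbf g)\Big]d\mathbf g\qquad\\ =\Xi_\varphi(x,\mathbf f_1,u)+o\big(1+\|a\|+|a_f(x)|\big).\end{aligned}\tag{6.4}$$
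We draw three conclusions.

**The function $a_f$ is small on $\Pi$.** Take $\varphi=1$ and $x\in\Pi$. As $x$ is ordinary, $\Xi_1=\mathbb E\Psi_g(\mathbf f_1,\tau_x,u)+o(1)$. After division by $1+\|a\|$, equation (6.4) has the form required in Lemma 6.2. So on $\Pi$ the function $a_f$ is within $o(1+\|a\|)$ of an affine function of $\tau$. By minimality, $\|a\|=o(1)$. In particular $p_f$ is bounded.

**The functions $p_f$ converge.** Take $u=0$ and average (6.4) over $x\in\Pi$ with weights $m(x)$. This gives
$$\int\varphi\,p_f\,d\mathbf g=\sum_x\pi(x)\,\Xi_\varphi(x,\mathbf f_1,0)+o(1).$$
The main term depends on the slice only through $\mathbf f_1$, and is equicontinuous in $\mathbf f_1$. The $p_f$ lie in a fixed compact subset of $C^0(\Omega')$, on which weak and uniform convergence agree. By Proposition 5.1(a), the points $\mathbf f_1$ that occur are $o(1)$-dense in $\Omega$.

By Arzelà–Ascoli, along a subsequence
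$$p_f=\Theta(\mathbf f_1,\cdot)+o(1)$$
uniformly over all slices. Here $\Theta$ is continuous and $\Theta(\mathbf f,\cdot)\in U_{\mathbf f}$ for all $\mathbf f\in\Omega$.

**The values at special points.** Let $x$ be special, and choose $x'\in\Pi$ with $\tau_{x'}=\tau_x+o(1)$. Subtract the two equations (6.4) with $\varphi=1$ and $u=0$. The result is
$$a_f(x)=\delta(x,\mathbf f_1)+o(1).$$

Since $f\cap g_0=f_1\cap g_0$, we may insert these conclusions in equation (2.1) for the pair $(f,g_0)$. Rename $(f_1,g_0)$ as $(f,g)$. We have shown that for every $g\in\mathcal G$, every interior $f$ and every factorization of $(f,g)$,
$$\sum_{i=1}^k\big(b_g(x_i)-\delta(x_i,\mathbf f)\big)+p_g(\mathbf f)=(\Theta-\lambda R)(\mathbf f,\mathbf g)+o(1).\tag{6.5}$$

### 6.4. Averaging over $f$

Fix $g\in\mathcal G$ and $\mathbf f\in\Omega$. Choose a slice with $g_0=1$ and $\mathbf f_1=\mathbf f+o(1)$, all of whose members are interior. Put $a(x)=b_g(x)-\delta(x,\mathbf f)$ on $\Sigma_g$. By (6.5), $\sum_ia(x_i)$ is constant up to $o(1)$ on all factorizations arising from this slice.

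Average over those with $x_1=x$, with weight $\psi_u$. We have $|\mathcal S(\{x,z\})|=(1+o(1))|\mathcal S|/(\mathrm Nx\,\mathrm Nz)$. So Proposition 5.1(a) and symmetry give
$$a(x)+\sum_{z\in\Sigma_g}m(z)a(z)E(\tau_z;\sigma,\tau_x,u)=\text{const}+o(1)$$
for every $x\in\Sigma_g$. By Lemma 6.2,
$$b_g(x)=\delta(x,\mathbf f)+\alpha_g(\mathbf f)+\beta_g(\mathbf f)\tau_x+o(1)\qquad(x\in\Sigma_g).\tag{6.6}$$

Fix $\mathbf f^\circ\in\Omega$. By (6.6), on every $\Sigma_g$ the difference $\delta(x,\mathbf f)-\delta(x,\mathbf f^\circ)$ is within $o(1)$ of an affine function of $\tau_x$. It is $o(1)$ at ordinary points.

By Lemma 4.4(ii), every $x\in\Sigma$ lies in some $\Sigma_g$ whose non-ordinary points have $m$-mass $o(1)$. On that $\Sigma_g$ the affine function must be $o(1)$. Hence
$$\delta(x,\mathbf f)=\delta(x,\mathbf f^\circ)+o(1)\qquad\text{for all }x\in\Sigma,\ \mathbf f\in\Omega .$$

Use (O1) to subtract $\delta(x,\mathbf f^\circ)$, and (O2) to subtract $\alpha_g(\mathbf f^\circ)+\beta_g(\mathbf f^\circ)\tau_x$ from each $b_g$. Then (6.6) gives $b_g=o(1)$, and (6.5) becomes
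$$p_g(\mathbf f)=(\Theta-\lambda R)(\mathbf f,\mathbf g)+o(1).$$
For each $g$ this holds on an $o(1)$-dense set of $\mathbf f$, hence on all of $\Omega$ by equicontinuity. This proves Proposition 6.1, and with it Theorems 2.1, A and B. ∎
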